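\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\db}{\bar\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\kahler}{K\"ahler }

\begin{document}

\title[Predicting Gaussian zeros]{Predicting the common zeros of Gaussian analytic functions from a wedge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the common zeros of $m\geq 2$ independent Gaussian Entire Functions on $\C^m$, the universal scaling limit of random zeros on compact \kahler manifolds. The correlations of this point process decay at a Gaussian rate. We prove that, nevertheless, the zeros in any half-space almost surely determine all the other zeros. More precisely, there is a positive critical angle such that the zeros in a wider wedge determine the whole process, while those in a narrower wedge do not. In $\C^2$ the critical angle is exactly $\pi/6$.
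\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a positive Hermitian holomorphic line bundle over a compact complex manifold $M$ of dimension $m$, with \kahler form equal to $\pi$ times the Chern form of $L$. The common zeros of $m$ independent standard Gaussian holomorphic sections of $L^n$ form a finite random subset of $M$. Let $Z_n$ be this set, read in normal coordinates at a point $z_0\in M$ and magnified by $\sqrt n$. By the scaling asymptotics of Bleher-Shiffman-Zelditch \cite{BSZ1}, $Z_n$ converges in distribution to a limit that depends only on $m$. The limit is the zero set $Z=F^{-1}(0)$ of the Gaussian entire map
$$
F=(f_1,\dots,f_m):\C^m\to\C^m,\qquad f_i(z)=\sum_{I\in\mathbb Z_{\geq0}^m}b_{i,I}\frac{z^I}{\sqrt{I!}},
$$
where the $b_{i,I}$ are independent standard complex Gaussian random variables.

The process $Z$ is stationary, and its correlation functions make distant zeros look independent: the truncated pair correlation at distance $r$ is $O(r^4e^{-r^2})$ \cite[Section 4]{BSZ1}. For $m=1$, Feng-Yao \cite{FY} used the splitting of correlation functions to prove a Poisson limit for the smallest distances between zeros. They expect the splitting to persist in all dimensions. They also stress that the short-range behavior changes, since nearby zeros repel for $m=1$, are neutral for $m=2$ and attract for $m\geq3$ \cite{BSZ2}.

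In this article we ask how independent distant zeros really are. This is the prediction problem: given the zeros in a region, can one find the zeros beyond it? Write $z=(\zeta,w)\in\C\times\C^{m-1}$. For $0<\theta\leq\pi$, define the sector and the wedge of opening $\theta$ by
$$
\Sigma_\theta=\{\zeta\neq0:\ |\arg\zeta|<\theta/2\},\qquad W_\theta=\Sigma_\theta\times\C^{m-1}.
$$
We say that a set $W$ \emph{determines} $Z$ if $Z$ is almost surely equal to a measurable function of $Z\cap W$. The main theorem is the following.

\begin{thm}\label{main}
For every $m\geq2$ there is an angle $0<\theta_m\leq\arcsin(1/m)$ such that $W_\theta$ determines $Z$ if $\theta>\theta_m$, and does not determine $Z$ if $\theta<\theta_m$. In dimension two,
$$\theta_2=\frac\pi6.$$
\end{thm}

Thus in $\C^2$, where nearby zeros are neutral like Poisson points, a wedge covering slightly more than one twelfth of the space fixes the position of every zero. Since $W_\pi$ is a half-space, we obtain

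\begin{cor}\label{half}
For $m\geq2$, every real half-space of $\C^m$ determines $Z$. In particular, the one-sided tail $\sigma$-field $\bigcap_{t>0}\sigma(Z\cap\{\Re\zeta>t\})$ equals $\sigma(Z)$ up to null sets.
\end{cor}

The critical angle is universal on compact manifolds. Write $X(\varphi)=\sum_{x\in X}\varphi(x)$. A \emph{predictor} is a function $\mathfrak p(X)=p(X(\chi_1),\dots,X(\chi_k))$, where $p$ is continuous and $\chi_j\in C_c(W_\theta)$. For $\varphi\in C_c(\C^m)$, set
$$
\operatorname{err}_\theta(\varphi)=\inf_{\mathfrak p}\lim_{n\to\infty}\E\min\{1,|Z_n(\varphi)-\mathfrak p(Z_n)|\}.
$$

\begin{cor}\label{compact}
Let $m\geq2$. For every $(M,L,z_0)$, we have $\operatorname{err}_\theta(\varphi)=0$ for all $\varphi$ if $\theta>\theta_m$, and $\operatorname{err}_\theta(\varphi)>0$ for some $\varphi$ if $\theta<\theta_m$.
\end{cor}

The reconstruction comes from a version of Max Noether's $AF+BG$ theorem in which vanishing is assumed only inside the wedge. Put $\jb z=(1+|z|^2)^{1/2}$, and call an entire function $h$ \emph{admissible} if
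\begin{equation}\label{adm}
|h(z)|\leq C\jb z^{s_0}e^{|z|^2/2}\quad\text{for some $C$ and $s_0$.}
\end{equation}

\begin{thm}\label{noether}
Let $m\geq2$ and $\theta>\arcsin(1/m)$. Almost surely, every admissible function that vanishes on $Z\cap W_\theta$ has the form $P_1f_1+\dots+P_mf_m$ with polynomials $P_i$. Consequently, $Z$ is the common zero set of the admissible functions that vanish on $Z\cap W_\theta$.
\end{thm}

None of this happens for $m=1$. Ghosh-Peres \cite{GP} proved that the zeros outside a disk then determine the number and the center of mass of the zeros inside, and nothing more. Stronger rigidity on bounded sets holds for some non-stationary Gaussian entire functions of one variable \cite{GK,KN}. In real dimension at least three, rigidity and its relation to the decay of correlations are much less understood; see \cite[Section 4]{GL1} and \cite{LR1}.

Prediction on unbounded sets has mostly been studied by linear methods, following Kolmogorov and Wiener. The closest results are those of Lachi\`eze-Rey \cite{LR2}, which extend work of Ghosh-Lebowitz \cite{GL2}. He showed that a process with a spectral gap is determined by the complement of a strictly convex cone, and that a process with purely atomic spectrum is determined by any open cone. These criteria do not apply to $Z$, whose structure factor is real analytic and tends to a positive constant.

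To prove Theorem \ref{noether}, we measure the distance $D(\zeta)$ from $h(\zeta,\cdot)$ to the polynomial combinations of the $f_i(\zeta,\cdot)$. We show that, up to errors $o(|\zeta|^2)$, the function $\log D$ is subharmonic in the plane and $\log D-m|\zeta|^2/2$ is subharmonic in the sector. If $m\sin\theta>1$, this is incompatible with \eqref{adm} unless $D=0$. This last step is the classical indicator argument for zeros with an angular density \cite{Le} (see also \cite{Ko}). The use of the Koszul complex for division with growth bounds goes back to H\"ormander \cite{H2}. For narrow wedges, we construct a rapidly decaying perturbation of $F$ that keeps all the zeros in the wedge in place.

We do not determine $\theta_m$ for $m\geq3$, where a count of parameters suggests the value $\arcsin(1/m!)$. We also leave open what happens at $\theta=\theta_m$.

\bigskip

\emph{Notation.} From now on $m\geq2$ and $q=m-1$. We write $\ell$ for Lebesgue measure, and intensities on $\C^m$ are taken with respect to $\lambda=\pi^{-m}\ell$. Balls are denoted by $B(x,r)$, and $B_r=B(0,r)$. Constants $c,C$ may change at each occurrence. In almost sure statements they may depend on $F$. The constant $-\infty$ counts as a subharmonic function.

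\section{Gaussian entire maps}

\subsection{Invariance and the Kac-Rice formula}

Each $f_i$ has covariance kernel $e^{z\cdot\bar z'}$. The law of $F$ is invariant under unitary changes of variable and under the maps $F\mapsto F(z-y)e^{z\cdot\bar y-|y|^2/2}$. Hence $Z$ and
$$F^*(z):=|F(z)|e^{-|z|^2/2}$$
are stationary. Sard's theorem, applied to $F-F(0)$, shows that almost surely $J:=\det dF$ does not vanish on $Z$.

For distinct points $X=(x_1,\dots,x_k)$, let $\gamma_X$ be the Gaussian law of $F$ conditioned to vanish on $X$. The Kac-Rice formula \cite[Theorem 6.4]{AW} states that
\begin{equation}\label{KR}
\E\sum_{\substack{X\in Z^k\\ \text{distinct}}}\Theta(X,F)=\int\frac{d\lambda^k(X)}{\det(e^{x_i\cdot\bar x_j})^m}\int\Theta(X,F)\prod_{i=1}^k|J(x_i)|^2\,\gamma_X(dF).
\end{equation}
The cited statement is for continuous $\Theta$. Both sides define locally finite measures off the diagonals, so it extends to all Borel $\Theta\geq0$. In particular, $Z$ has intensity $m!$, and almost surely distinct zeros have distinct first coordinates.

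We will use the expansion $F(\zeta,w)=\sum_{k\geq0}F_k(w)\zeta^k/\sqrt{k!}$. The components $f_{i,k}$ of the $F_k$ are independent Gaussian Entire Functions on $\C^q$.

\begin{lem}\label{as}
Fix $\theta$ and let $E=\partial W_\theta\cup\{z:|z|\in\mathbb N\}$. Almost surely:
\begin{enumerate}
\item[(i)] $F^*(z)\leq C\jb z$, $\ |dF(z)|\leq C\jb z^2e^{|z|^2/2}$, and $|F_k(w)|\leq C(k+1)\jb we^{|w|^2/2}$ for all $k$;
\item[(ii)] $\int (F^*)^{1-2m}\jb z^{-2m-1}d\ell<\infty$;
\item[(iii)] $F^*(z)\geq c\jb z^{-8m}$ for $z\in E$.
\end{enumerate}
\end{lem}

\begin{proof}
The supremum of $F^*$ over a unit ball has finite moments of all orders, which do not depend on the center. The same holds for each $F_k$. The Borel-Cantelli lemma gives the first and third bounds in (i), and Cauchy's estimate on $B(z,1/\jb z)$ gives the second. The integral in (ii) has finite expectation, because $F^*(z)$ is the norm of a standard Gaussian vector in $\C^m$.

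For an integer $r$, the set $E\cap B_r$ has an $r^{-8m-3}$-net with $O(r^{16m^2-3})$ points. At each of them, $F^*\leq2r^{-8m}$ with probability $O(r^{-16m^2})$. Almost surely this happens at no point of the net once $r$ is large. By (i), $F^*$ is $Cr^2$-Lipschitz on $B_r$, and (iii) follows.
\end{proof}

\subsection{Fock spaces and the $\db$-equation}

For $a,b>0$, put $\Phi(z)=a|\zeta|^2+b|w|^2$. Let $\F_{a,b}$ be the space of entire functions with
$$\|h\|^2=ab^q\int|h|^2e^{-\Phi}d\lambda<\infty,$$
and let $\F_a=\F_{a,a}$. The normalized reproducing kernels $k_x$ satisfy $\|k_x\|=1$ and $\langle h,k_x\rangle=h(x)e^{-\Phi(x)/2}$. Translations act unitarily, and permute the $k_x$ up to phases. The next lemma is a dimension count in the spirit of Landau \cite{La}.

\begin{lem}\label{landau}
Let $Y$ be a stationary simple point process of intensity $\varrho<ab^q$. With positive probability, some nonzero $h\in\F_{a,b}$ vanishes on $Y$.
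\end{lem}

\begin{proof}
Let $\kappa(x,Y)$ be the squared norm of the projection of $k_x$ onto the closed span of $\{k_y:y\in Y\}$. Taking the trace of this projection gives $ab^q\int\kappa(x,Y\cap B_R)\,d\lambda(x)=\#(Y\cap B_R)$. For $|x|<R-r$, the integrand is at least $\kappa(x,Y\cap B(x,r))$. Hence
$$ab^q\lambda(B_{R-r})\,\E\kappa(0,Y\cap B_r)\leq\varrho\lambda(B_R).$$
Letting $R\to\infty$ and then $r\to\infty$, we get $\E\kappa(0,Y)<1$.
\end{proof}

We recall H\"ormander's estimates \cite[Theorem 2.2.1$'$]{H1}, \cite[Theorem 4.4.2]{H3}. Let $\beta$ be a $\db$-closed $(0,1)$-form. If $\Psi-\eta|z|^2$ is plurisubharmonic for some $\eta>0$, then $\db u=\beta$ has a solution with
\begin{equation}\label{H1}
\int|u|^2e^{-\Psi}\leq C_\eta\int|\beta|^2e^{-\Psi}.
\end{equation}
If $\Psi$ is merely plurisubharmonic, there is a solution with
\begin{equation}\label{H2}
\int|u|^2\jb z^{-4}e^{-\Psi}\leq C\int|\beta|^2e^{-\Psi}.
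\end{equation}
We also use the interior estimate
\begin{equation}\label{interior}
|u(x)|^2e^{-\Psi(x)}\leq C\int_{B(x,1/2)}|u|^2e^{-\Psi}+C\sup_{B(x,1/2)}|\db u|^2e^{-\Psi},
\end{equation}
which is uniform in $x$ when $\Psi$ is zero or a real quadratic form.

Finally, we need a weighted Koppelman formula of the type introduced in \cite{BA}. For a form $u$ on $\C^q$, put $|u|_k=|u|e^{k|w|^2/2}$. Call $u$ \emph{$k$-tempered} if $\jb w^{-t}|u|_k\in L^1$ for some $t$.

\begin{lem}\label{kop}
Let $k\geq1$. There is an operator $T$ from $(0,j)$-forms to $(0,j-1)$-forms on $\C^q$, bounded for each of the norms $\|\jb w^{-t}|u|_k\|_{L^p}$ with $p\in\{1,\infty\}$, such that
$$u=\db Tu+T\db u+\Pi u$$
whenever $u$ and $\db u$ are $k$-tempered. Here $\Pi u=0$ if $j<q$, while for $j=q$,
$$|\Pi u|_k(x)=c\,\Big|\int e^{kw\cdot\bar x-k|x|^2/2}\,u\wedge dw\Big|.$$
\end{lem}

\begin{proof}
For $q=1$, let $T$ and $\Pi$ vanish on functions, and set
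\begin{align*}
T(u\,d\bar w)(x)&=\frac1\pi\int\frac{e^{k(w-x)\bar x}}{x-w}u(w)\,d\ell(w),\\
\Pi(u\,d\bar w)(x)&=\Big(\frac k\pi\int e^{k(w-x)\bar x}u(w)\,d\ell(w)\Big)d\bar x.
\end{align*}
For smooth compactly supported forms, the identity follows from the Cauchy-Pompeiu formula. The bounds follow from
$$|e^{k(w-x)\bar x}|=e^{k(|w|^2-|x|^2-|w-x|^2)/2}.$$
For general $q$, let $T_i$ and $\Pi_i$ act in the $i$-th variable. Take $T=\sum_i\Pi_1\cdots\Pi_{i-1}T_i$ and $\Pi=\Pi_1\cdots\Pi_q$. Then $\db T+T\db=\sum_i\Pi_1\cdots\Pi_{i-1}(1-\Pi_i)=1-\Pi$. Cutting off and mollifying extends the identity to tempered forms.
\end{proof}

\section{Proof of Theorem \ref{noether}}

We may assume that $\theta\leq\pi/2$, and we write $\Sigma=\Sigma_\theta$. The exceptional null event in this section does not depend on $h$.

\subsection{The distance to the ideal}

For an integer $s\geq1$, let $\mathcal B_s$ be the Banach space of entire functions on $\C^q$ with
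$$\|u\|_s=\sup_w|u(w)|\jb w^{-s}e^{-|w|^2/2}<\infty.$$
Let $\mathcal P_s$ be the space of $\C^m$-valued polynomials in $w$ of degree less than $s$, with the Euclidean norm of the coefficients. We write $P\cdot F=\sum_iP_if_i$. If $h$ satisfies \eqref{adm} and $s\geq s_0$, then $\zeta\mapsto h(\zeta,\cdot)$ is a holomorphic map into $\mathcal B_s$. We define
$$
D_s(\zeta)=\min_{P\in\mathcal P_s}\|h(\zeta,\cdot)-P\cdot F(\zeta,\cdot)\|_s.
$$
This quantity decreases with $s$, and $D_s(\zeta)\leq C\jb\zeta^{s_0}e^{|\zeta|^2/2}$.

\begin{lem}\label{sub}
Almost surely, the following holds for every $s$. For all $\zeta\in\C$ and $P\in\mathcal P_s$,
\begin{equation}\label{indep}
\|P\cdot F(\zeta,\cdot)\|_s\geq c\jb\zeta^{-C}e^{|\zeta|^2/2}\|P\|.
\end{equation}
Moreover, for every admissible $h$ with $s_0\leq s$ and every large $R$, there is a subharmonic function $\phi_R$ such that
\begin{equation}\label{almostsub}
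\big|\log\big(D_s(\zeta)+e^{-R^3/2}\big)-\phi_R(\zeta)\big|\leq C\log R\quad\text{for }|\zeta|\leq R.
\end{equation}
\end{lem}

Note that \eqref{indep} makes $D_s$ continuous.

\begin{proof}
\emph{Step 1.} Define $\Xi:\mathcal P_s^{N+1}\to\mathcal B_s$ by $\Xi(P_0,\dots,P_N)=\sum_kP_k\cdot F_k$. By Lemma \ref{as}(i), $\|\Xi\|\leq CN^2$. We claim that almost surely, for all large $N$, the map $\Xi$ has a left inverse $\Lambda$ with $\|\Lambda\|\leq N^C$.

Let $r=N^2$, and let $(u,v)$ be the average of $u\bar ve^{-|w|^2}$ over $\{|w|<r\}$. Consider the Gram matrix of the $O(N)$ functions $(w/r)^If_{i,k}$, where $|I|<s$, $i\leq m$ and $k\leq N$. Its mean is block diagonal. Each block is the Gram matrix of the monomials on the unit ball, so the mean is at least $c$ times the identity.

By Wick's formula, the variance of each entry is at most the average of $e^{-|w-w'|^2}$ over $|w|,|w'|<r$, which is $O(r^{-2})$. Thus the Gram matrix is at least $c/2$, except with probability $O(N^2r^{-2})=O(N^{-2})$. This is summable. We take for $\Lambda u$ the coefficients of the orthogonal projection of $u$ onto the range of $\Xi$. Since $(u,u)\leq\jb r^{2s}\|u\|_s^2$, the claim follows.

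\emph{Step 2.} Let $N=\lceil R^3\rceil$ and $|\zeta|\leq R$, and put $v_\zeta=(\zeta^k/\sqrt{k!})_{k\leq N}$. For large $R$ we have $|v_\zeta|\geq\frac12e^{|\zeta|^2/2}$, and Lemma \ref{as}(i) gives
$$
\|P\cdot F(\zeta,\cdot)-\Xi(v_\zeta\otimes P)\|_s\leq C\|P\|\sum_{k>N}\frac{kR^k}{\sqrt{k!}}\leq e^{-N}\|P\|.
$$
By Step 1, $\|\Xi(v_\zeta\otimes P)\|_s\geq N^{-C}|v_\zeta|\|P\|$. This proves \eqref{indep}.

Let $D'(\zeta)$ be the distance from $h(\zeta,\cdot)$ to $\Xi(v_\zeta\otimes\mathcal P_s)$. The minimizers for $D_s$ and $D'$ satisfy $\|P\|\leq R^Ce^{R^2}$. Hence $|D_s-D'|\leq\frac12e^{-R^3/2}$ for large $R$.

\emph{Step 3.} The subspace $v_\zeta\otimes\mathcal P_s$ is the kernel of
$$A_\zeta(P_0,\dots,P_N)=\big(\sqrt{k+1}\,P_{k+1}-\zeta P_k\big)_{0\leq k<N}.$$
The adjoint $A_\zeta^*$ is the restriction of $\mathfrak a^*-\bar\zeta$ to the sequences supported in $\{k<N\}$, where $\mathfrak a$ is the annihilation operator. Since $[\mathfrak a,\mathfrak a^*]=1$, we have $\|A_\zeta^*x\|\geq\|x\|$. Therefore $\dist(x,\ker A_\zeta)\leq\|A_\zeta x\|$. Set
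$$
Q(\zeta)=\|(1-\Xi\Lambda)h(\zeta,\cdot)\|_s+\|A_\zeta\Lambda h(\zeta,\cdot)\|.
$$
The bounds on $\Xi$, $\Lambda$ and $A_\zeta$ give $R^{-C}Q\leq D'\leq R^CQ$ for $|\zeta|\leq R$. Both terms of $Q$ are norms of holomorphic maps, so $\phi_R=\log(Q+e^{-R^3/2})$ is subharmonic. It satisfies \eqref{almostsub}.
\end{proof}

\subsection{A holomorphic transform on the sector}

The vanishing of $h$ enters through the next lemma.

\begin{lem}\label{transform}
Almost surely, the following holds for every admissible $h$ that vanishes on $Z\cap W_\theta$. There is an integer $K$, and for all large $s$ there are continuous functions $G_s\geq0$ on $\Sigma$, decreasing in $s$, such that $\log G_s$ is subharmonic and
\begin{align}
G_{s+K}(\zeta)&\leq C_s\jb\zeta^K\sup_{|\zeta'-\zeta|\leq1}e^{-m|\zeta'|^2/2}D_s(\zeta'),\label{GD}\\
D_{s+K}(\zeta)&\leq C_s\jb\zeta^me^{m|\zeta|^2/2}G_s(\zeta)\label{DG}
\end{align}
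whenever $\zeta\in\Sigma$ and $\dist(\zeta,\partial\Sigma)>1$.
\end{lem}

\begin{proof}
Below, $K$ is a sufficiently large integer that depends only on $m$ and $s_0$.

\emph{Step 1: the Koszul forms.} We work in the exterior algebra generated by the $d\bar z_j$ and by symbols $e_1,\dots,e_m$. Let $\iota$ be the antiderivation with $\iota e_i=f_i$ and $\iota\,d\bar z_j=0$. Then $\iota^2=0$ and $\iota\db=-\db\iota$. On $\C^m\setminus Z$, put
$$\sigma=|F|^{-2}\sum_i\bar f_ie_i,\qquad\sigma_k=\sigma\wedge(\db\sigma)^{k-1}.$$
Since $\iota\sigma=1$, we have $\iota\sigma_{k+1}=\db\sigma_k$. Write $\sigma_m=\Omega\wedge e_1\wedge\dots\wedge e_m$, where $\Omega$ is a $(0,q)$-form. As $\sigma_{m+1}=0$, the form $\Omega$ is $\db$-closed off $Z$. Also, each $f_i\Omega$ is, up to sign, $\db$ of a coefficient of $\sigma_{m-1}$.

We have $|\sigma_k|\leq C|dF|^{k-1}|F|^{1-2k}$. Hence Lemma \ref{as}(i),(ii) give
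\begin{equation}\label{sigmaint}
\int|\sigma_k|\,e^{k|z|^2/2}\jb z^{-4m-1}d\ell<\infty,\qquad1\leq k\leq m.
\end{equation}
Call $\zeta$ \emph{regular} if the hyperplane $\{\zeta\}\times\C^q$ misses $Z$ and the integrals \eqref{sigmaint} over this hyperplane are finite. Almost every $\zeta$ is regular.

\emph{Step 2: the transform.} For $x\in\C^q$, let $g_x(w)=e^{qw\cdot\bar x-q|x|^2/2}$, so that $|g_x(w)|=e^{q(|w|^2-|w-x|^2)/2}$. For regular $\zeta$, define
$$
\Gamma(\zeta,x)=\int_{\{\zeta\}\times\C^q}g_x\,h\,\Omega\wedge dw.
$$
By \eqref{sigmaint}, this is continuous in $x$ and locally integrable in $\zeta$.

Every zero $y\in Z\cap W_\theta$ is simple and $h(y)=0$, so $h\Omega=O(|z-y|^{2-2m})$ near $y$. The boundary terms on small spheres around $y$ therefore tend to zero, and $\db(h\Omega)=0$ on $W_\theta$ in the sense of currents. Test this identity against $\varphi(\zeta)\chi(w/r)g_x\,d\zeta\wedge dw$, where $\varphi\in C_c^\infty(\Sigma)$ and $\chi$ is a cutoff function, and let $r\to\infty$. We find that $\Gamma(\cdot,x)$ agrees almost everywhere on $\Sigma$ with a holomorphic function $\widetilde\Gamma(\cdot,x)$. Set
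$$G_s(\zeta)=\sup_{x\in\mathbb Q[i]^q}\jb x^{-s}|\widetilde\Gamma(\zeta,x)|.$$
For almost every $\zeta\in\Sigma$, we then have $|\Gamma(\zeta,x)|\leq G_s(\zeta)\jb x^s$ for all $x$.

\emph{Step 3: proof of \eqref{GD}.} Let $\zeta$ be regular and $P\in\mathcal P_s$. On the hyperplane, $g_x(P\cdot F)\Omega$ is integrable, and it is $\db$ of an integrable form. By Stokes' theorem, we may replace $h$ by $h-P\cdot F$ in the definition of $\Gamma$. Since $\jb w^{t}e^{-q|w-x|^2/2}\leq C_t\jb x^t$, we obtain
$$
|\Gamma(\zeta,x)|\leq C_s\jb x^{s+K}e^{-m|\zeta|^2/2}D_s(\zeta)\int|\Omega|\,e^{m|z|^2/2}\jb w^{-K}d\ell(w).
$$
By \eqref{sigmaint}, the last integral has average at most $C\jb\zeta^K$ over the unit disk centered at $\zeta$. The mean value inequality for $\widetilde\Gamma(\cdot,x)$ now gives \eqref{GD}. Using smaller disks, we see that $G_s$ is locally bounded on $\Sigma$ for large $s$. It is then a locally bounded supremum of moduli of holomorphic functions. Hence it is continuous, and its logarithm is subharmonic.

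\emph{Step 4: proof of \eqref{DG}.} By continuity, it suffices to treat almost every regular $\zeta\in\Sigma$. We restrict all forms to the hyperplane. The form $u_k=h\sigma_k$ has degree $(0,k-1)$ and is $(k-1)$-tempered. Moreover, $\iota u_1=h$ and $\iota u_{k+1}=\db u_k$. We apply Lemma \ref{kop} to the coefficients of forms, always with the weight in which they are tempered, and define
$$
u_m'=u_m,\qquad u'_k=u_k+\iota Tu'_{k+1}\quad(k=m-1,\dots,1).
$$
Then $u'_k$ is $(k-1)$-tempered and $\iota u'_k=\iota u_k$. For $k\geq2$, put $r_k=u'_k-\db Tu'_k$. We have
$$
\db u'_k=\iota u_{k+1}-\iota\db Tu'_{k+1}=\iota r_{k+1}\qquad(1\leq k<m).
$$
Lemma \ref{kop} gives $r_m=\Pi u_m$, and $r_k=T\db u'_k=T\iota r_{k+1}$ for $2\leq k<m$. So the $\C^m$-valued function $u'_1$ satisfies
$$
u'_1\cdot F=h,\qquad\db u'_1=\iota(T\iota)^{m-2}\,\Pi u_m.
$$
Here $|\Pi u_m|_q(x)=c|\Gamma(\zeta,x)|\leq cG_s(\zeta)\jb x^s$. By Lemma \ref{as}(i), each of the $q$ factors $\iota$ lowers the weight by one, at the cost of a factor $C\jb\zeta e^{|\zeta|^2/2}\jb w$. Thus
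$$
|\db u'_1|\leq A\jb w^{s+q},\qquad A=C_s\jb\zeta^qe^{q|\zeta|^2/2}G_s(\zeta).
$$

Apply \eqref{H2} with $\Psi=2(s+2q+1)\log\jb w$, and then \eqref{interior}. We get a function $v$ with $\db v=\db u'_1$ and $|v|\leq C_sA\jb w^{s+2q+3}$. The difference $P=u'_1-v$ is entire. By \eqref{adm}, \eqref{sigmaint} and the $L^1$ bounds for $T$, the function $u'_1$ is integrable against a power of $\jb w$ that depends only on $m$ and $s_0$. Hence $P\in\mathcal P_{s+K}$. Finally, $h-P\cdot F=v\cdot F$, and Lemma \ref{as}(i) gives \eqref{DG}.
\end{proof}

\subsection{Proof of Theorem \ref{noether}}

Let $h$ be admissible and vanish on $Z\cap W_\theta$. For large $s$, define
$$
U_s(\zeta)=\limsup_{R\to\infty,\ \zeta'\to\zeta}R^{-2}\log D_s(R\zeta'),
$$
and define $V_s$ on $\Sigma$ in the same way from $G_s$. Both are homogeneous of degree $2$, and $U_s\leq|\zeta|^2/2$.

For subharmonic functions $u_R$ that are locally bounded above, a limit of this kind is the decreasing limit of the upper regularizations of $\sup_{R\geq R_0}u_R$. It is therefore subharmonic. Thus $V_s$ is subharmonic on $\Sigma$. By \eqref{almostsub}, $U_s$ is subharmonic on the unit disk, and by homogeneity on $\C$. Lemma \ref{transform} gives
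\begin{equation}\label{UV}
V_{s+K}+\tfrac m2|\zeta|^2\leq U_s,\qquad U_{s+K}\leq V_s+\tfrac m2|\zeta|^2\qquad\text{on }\Sigma.
\end{equation}

Suppose that a function $r^2H(t)$, in polar coordinates, is subharmonic and not identically $-\infty$. Then $H$ is continuous and $\mu=H''+4H$ is a positive measure. Two integrations by parts give
\begin{equation}\label{trig}
H(t_0-\tfrac\pi4)+H(t_0+\tfrac\pi4)=\frac12\int_{|t-t_0|<\pi/4}\cos(2(t-t_0))\,d\mu(t).
\end{equation}
In particular, $H\leq1/2$ implies $H\geq-1/2$.

Assume that no $U_s$ is identically $-\infty$. Then $U_s\geq-|\zeta|^2/2$ for all $s$, so the decreasing limit $U=\lim_sU_s=r^2H(t)$ is finite and subharmonic. By \eqref{UV}, $U-\frac m2|\zeta|^2=\lim_sV_s$ is subharmonic on $\Sigma$. This means that $\mu\geq2m\,dt$ on $(-\theta/2,\theta/2)$. Taking $t_0=0$ in \eqref{trig}, we get
$$
1\geq H(-\tfrac\pi4)+H(\tfrac\pi4)\geq m\int_{-\theta/2}^{\theta/2}\cos2t\,dt=m\sin\theta,
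$$
contrary to the hypothesis.

Hence $U_s\equiv-\infty$ for some $s$. By compactness of the unit circle, this means that $|\zeta|^{-2}\log D_s(\zeta)\to-\infty$ as $\zeta\to\infty$. Let $d=\dim\mathcal P_s$, and fix $w_0,\dots,w_d\in\C^q$. Form the determinant of the values of the $d+1$ functions $h$ and $w^If_i$ ($|I|<s$, $i\leq m$) at the points $(\zeta,w_j)$. It is an entire function of $\zeta$, bounded by $D_s(\zeta)e^{C\jb\zeta^2}$. So it vanishes identically, for every choice of the $w_j$.

By \eqref{indep}, the functions $w^If_i(\zeta,\cdot)$ are linearly independent for each $\zeta$. It follows that $h(\zeta,\cdot)=P(\zeta)\cdot F(\zeta,\cdot)$ for a unique $P(\zeta)\in\mathcal P_s$. The map $\zeta\mapsto P(\zeta)$ is holomorphic by Cramer's rule, and it has polynomial growth by \eqref{indep}. So it is a polynomial. The last assertion of the theorem follows, because the $f_i$ are admissible by Lemma \ref{as}(i). \qed

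\section{Proof of Theorem \ref{main}}

The remaining work concerns narrow wedges. We first show that almost all of $Z$ can be interpolated in certain spaces $\F_{a,b}$ with $b<1$. We then construct a function of growth smaller than $F$ that vanishes on $Z\cap W_\theta$, and finally use it to move the other zeros.

\subsection{The interpolation defect}

For $y\in Z$, let $\nu(y)=\#(Z\cap B(y,2))$. Any two points of a unit ball are within distance $2$, so
\begin{equation}\label{overlap}
\sum_{x\in Z}\nu(x)^{-1}1_{B(x,1)}\leq1.
\end{equation}
Define
\begin{equation}\label{defect}
e(y)=\inf_{g\in\F_{a,b}}\sum_{x\in Z}\frac{\nu(y)}{\nu(x)}\,|\langle g,k_x\rangle-\delta_{xy}|^2.
\end{equation}
The choice $g=0$ shows that $e(y)\leq1$. Let $\tau(a,b)$ be the intensity of the stationary random measure $\sum_ye(y)\delta_y$.

\begin{lem}\label{tau}
\emph{(i)} For fixed $b$, we have $\tau(a,b)\to0$ as $a\to\infty$.

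\emph{(ii)} If $m=2$ and $a>2$, then $\tau(a,1-\delta)=o(\delta)$ as $\delta\to0$.
\end{lem}

\begin{proof}
For (i), the choice $g=k_y$ gives $e(y)\leq\nu(y)\sum_{x\neq y}e^{-\Phi(x-y)}$. This tends to zero almost surely, since distinct zeros have distinct first coordinates. Dominated convergence concludes.

For (ii), let $\E_0$ denote expectation under $\gamma_{\{0\}}$. By \eqref{KR},
\begin{equation}\label{palm}
\tau(a,1-\delta)=\E_0\big[|J(0)|^2e(0)\big].
\end{equation}
Write $a=2+2\varepsilon$ and $r=\delta^{-1/2}$. Let $\mathcal H$ be the Fock space of $\C^2$-valued entire functions of $\zeta$ with weight $e^{-(1+\varepsilon)|\zeta|^2}$, normalized so that $|\phi(\zeta)|\leq\|\phi\|e^{(1+\varepsilon)|\zeta|^2/2}$.

\emph{Step 1: exact interpolation at $b=1$.} Assume that $F(0)=0$, and put $\phi_0(\zeta)=F(\zeta,0)/\zeta$. For finitely many $c_j,w_j\in\C$, define
$$
g(z)=\frac1{J(0)}\bigg(\frac{\det(\phi_0(\zeta),F(z))}{w}-\sum_jc_j\frac{\det(F(\zeta,w_j),F(z))}{w-w_j}\bigg).
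$$
Each quotient is entire. The first equals $J(0)$ at the origin and vanishes on the rest of $Z$. The others vanish on all of $Z$. So $g(x)=\delta_{x0}$ for $x\in Z$. If all $|w_j|\leq r/4$ and $|w|\geq r/2$, then
$$
|J(0)g(z)|\leq\frac{|F(z)|}{|w|}e^{(1+\varepsilon)|\zeta|^2/2}\Big(\big\|\phi_0-\sum_jc_jF(\cdot,w_j)\big\|+\frac4r\sum_j|c_jw_j|\,\|F(\cdot,w_j)\|\Big).
$$
Let $\epsilon_r$ be the infimum of the last bracket over all such choices. Then $\epsilon_r\leq\|\phi_0\|\leq C\|F(\cdot,0)\|$.

The closed span of the $F(\cdot,w)$, $w\in\C$, contains the vectors $\partial_w^jF(\cdot,0)/\sqrt{j!}$ for $j\geq1$. These are independent identically distributed Gaussian vectors with full support in $\mathcal H$, so they are almost surely dense. Hence $\epsilon_r\to0$ almost surely as $r\to\infty$.

\emph{Step 2: passing to $b=1-\delta$.} Let $\chi(w)$ be a cutoff function that equals $1$ for $|w|\leq r$ and $0$ for $|w|\geq2r$, with $|d\chi|\leq C/r$. Solve $\db u=g\,\db\chi$ by \eqref{H1}, with the weight $\Phi=a|\zeta|^2+(1-\delta)|w|^2$. Then $\chi g-u\in\F_{a,1-\delta}$, and its value at $x\in Z$ is $\delta_{x0}-u(x)$. For $|w|\leq3r$, the weights $e^{-\Phi}$ and $e^{-a|\zeta|^2-|w|^2}$ differ by a factor of at most $e^9$. Using \eqref{H1}, \eqref{interior}, \eqref{overlap} and the mean value inequality for $g$, we get
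$$
\sum_{x\in Z}\frac{|u(x)|^2e^{-\Phi(x)}}{\nu(x)}\leq\frac C{r^2}\int_{r/2<|w|<3r}|g|^2e^{-a|\zeta|^2-|w|^2}d\ell.
$$
Optimizing over $c_j$ and $w_j$ yields
\begin{equation}\label{e0}
|J(0)|^2e(0)\leq C\delta\,\nu(0)\,\epsilon_r^2M_r,\qquad M_r=\frac1{r^2}\int_{|w|<3r}(F^*)^2e^{-\varepsilon|\zeta|^2}d\ell.
\end{equation}

\emph{Step 3: moments.} The quantities $M_r^{1/2}$, $\|F(\cdot,0)\|$ and $\|F\|_{C^2(B_2)}$ are seminorms of the Gaussian vector $F$. Their second moments are bounded uniformly in $r$, and hence so are all their moments. Conditioning $F$ to vanish at finitely many points can only decrease these moments.

If $F(0)=F(x)=0$ with $|x|<2$, then $|J(x)|\leq C|x|\,\|F\|_{C^2(B_2)}^2$. By the Kac-Rice formula, for $\Theta\geq0$,
$$
\E_0[(\nu(0)-1)\Theta]=\int_{|x|<2}\frac{d\lambda(x)}{(e^{|x|^2}-1)^2}\int|J(x)|^2\,\Theta\,d\gamma_{\{0,x\}}.
$$
Since $|x|^{-2}$ is locally integrable on $\C^2$, the measure $\nu(0)\,d\gamma_{\{0\}}$ is finite, and $M_r$ and $\|F(\cdot,0)\|$ have uniformly bounded moments with respect to it. The Cauchy-Schwarz inequality and dominated convergence give $\E_0[\nu(0)\epsilon_r^2M_r]\to0$. Together with \eqref{palm} and \eqref{e0}, this proves (ii).
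\end{proof}

\subsection{A small function vanishing on the zeros in a wedge}

\begin{lem}\label{construct}
Let $\theta<\pi/2$. Suppose that, for some $a>0$ and $0<b<1$,
\begin{equation}\label{criterion}
a\sin\theta+\frac{4\tau(a,b)}{(1-b)^q}<1.
\end{equation}
Then there is $\alpha<1$ such that, with positive probability, some nonzero $h\in\F_\alpha$ vanishes on $Z\cap W_\theta$.
\end{lem}

\begin{proof}
By \eqref{criterion}, we can choose $a',b',\eta>0$ such that
\begin{equation}\label{budget}
a'(b')^q>4\tau(a,b),\qquad a\sin\theta+a'+\eta<1,\qquad b+b'+\eta<1.
\end{equation}
We split $Z$ into a well-behaved set $X$ and a sparse set $Y$, and treat them by two separate factors.

\emph{Step 1: the splitting.} Let $e_A(y)$ be the infimum in \eqref{defect} restricted to $\|g\|\leq A\nu(y)^{-1/2}$. It is attained, by weak compactness. The corresponding intensity $\tau_A$ decreases to $\tau(a,b)$ as $A\to\infty$. Fix $A$ with $4\tau_A<a'(b')^q$.

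Tile $\C^m$ by cubes of a large integer side $r$, using a uniformly shifted grid. For a cube $Q$, let $Z_Q$ be the set of zeros in $Q$ at distance at least $\sqrt r$ from $\partial Q$. Replace $Z_Q$ by the empty set if it has more than $r^{2m+1}$ points. The zeros discarded in this way have intensity $o(1)$ as $r\to\infty$, because the variables $r^{-2m}\#(Z\cap Q)$ are uniformly integrable.

Let $N=\#Z_Q$ and $v_x=\nu(x)^{-1/2}k_x$. Multiplying the minimizer for $e_A(y)$ by $\nu(y)^{1/2}$, we obtain vectors $g'_y$ of norm at most $A$ such that
$$
\big(\langle g'_y,v_x\rangle\big)_{x,y\in Z_Q}=1+\mathcal E,\qquad\|\mathcal E\|_{HS}^2\leq\sum_{y\in Z_Q}e_A(y).
$$
Let $k$ be the number of singular values of $1+\mathcal E$ that are at least $1/2$. Then $N-k\leq4\|\mathcal E\|_{HS}^2$. If $k\geq1$, the $k$-th singular value of the map $g\mapsto(\langle g,v_x\rangle)_{x\in Z_Q}$ is at least $(2A\sqrt N)^{-1}$. So, given any subspace of dimension $k-1$, some $v_x$ lies at distance at least $(2AN)^{-1}$ from it.

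Choose a $k$-element set $X_Q\subset Z_Q$ that maximizes the Gram determinant of the $v_x$, breaking ties lexicographically. By maximality, each $v_y$ with $y\in X_Q$ is at distance at least $(2AN)^{-1}$ from the span of the other chosen vectors. Hence there are $g_y\in\F_{a,b}$ with
\begin{equation}\label{dual}
\|g_y\|\leq2Ar^{2m+1},\qquad\langle g_y,k_x\rangle=\delta_{xy}\quad(x,y\in X_Q).
\end{equation}
Put $X=\bigcup_QX_Q$ and $Y=Z\setminus X$. The set $Y$ is stationary, and its intensity is at most $4\tau_A+o(1)$. For large $r$, Lemma \ref{landau} shows that with positive probability some nonzero $h_1\in\F_{a',b'}$ vanishes on $Y$.

\emph{Step 2: a weight adapted to the wedge.} Define $\psi(\zeta)=|\zeta|^2H(\arg\zeta)$, where
$$
H(t)=\begin{cases}a(1-\cos\theta\cos2t),&|t|\leq\theta/2,\\ a\sin\theta\,|\sin2t|,&\theta/2\leq|t|\leq\pi.\end{cases}
$$
The two expressions and their derivatives agree at $\pm\theta/2$, and $H''+4H\geq0$. Thus $\psi$ is subharmonic, and $\psi\leq a\sin\theta\,|\zeta|^2$. Put $\Psi=\psi(\zeta)+b|w|^2+\eta|z|^2$. On $W_\theta$ it coincides with the quadratic form
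$$\Psi_0=\Phi+\eta|z|^2-a\cos\theta\,\Re\zeta^2.$$
For $y\in X$, let $p_y$ be the entire function $g_y\exp(\eta z\cdot\bar y-\frac\eta2|y|^2-\frac a2\cos\theta\,\zeta^2)$, multiplied by a phase so that $p_y(y)>0$. By \eqref{dual},
\begin{equation}\label{peak}
|p_y(z)|e^{-\Psi_0(z)/2}\leq2Ar^{2m+1}e^{-\eta|z-y|^2/2}.
\end{equation}
The matrix $(p_y(x)e^{-\Psi_0(x)/2})_{x,y\in X}$ differs from the identity only when $x$ and $y$ lie in different cubes, and then $|x-y|\geq\sqrt r$. Each cube contains at most $r^{2m+1}$ points of $X$. By Schur's test, this matrix is within $1/4$ of the identity in operator norm if $r$ is large. We fix such an $r$.

\emph{Step 3: interpolation.} We use the cutoff method familiar from \cite{BO}. Let $W'=W_\theta+(t,0)$ with $t$ large, and let $X'=X\cap W'$. The points of $X'$ are at distance at least $t\sin(\theta/2)$ from $\partial W_\theta$. Let $\chi(\zeta)$ be a cutoff function supported in $\Sigma_\theta$, with bounded gradient, that equals $1$ at the points of $\Sigma_\theta$ at distance at least $1$ from the boundary.

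For $\xi\in l^2(X')$, put $h'_\xi=\chi\sum_y\xi_yp_y$. By \eqref{peak} and Schur's test,
$$
\int|h'_\xi|^2e^{-\Psi}\leq C\|\xi\|^2,\qquad\int|\db h'_\xi|^2e^{-\Psi}\leq Ce^{-ct^2}\|\xi\|^2,
$$
with deterministic constants that do not depend on $t$. Let $u_\xi$ be the solution of $\db u_\xi=\db h'_\xi$ of minimal norm in $L^2(e^{-\Psi})$. It is holomorphic on the unit balls around the points of $X'$. By \eqref{H1} and \eqref{interior},
$$\sum_{x\in X'}|u_\xi(x)|^2e^{-\Psi(x)}\leq Ce^{-ct^2}\|\xi\|^2.$$
For a large deterministic $t$, the operator $\xi\mapsto\big((h'_\xi-u_\xi)(x)e^{-\Psi(x)/2}\big)_{x\in X'}$ is therefore within $1/2$ of the identity, and so it is invertible.

Consequently, there is a nonzero entire $h_2\in L^2(e^{-\Psi})$ that vanishes at all but one point of $X'$. (If $X'$ is empty, take $h_2=1$.) Multiply $h_1h_2$ by an affine function that vanishes at the remaining point. The product is nonzero and vanishes on $Z\cap W'$. By \eqref{budget}, it belongs to $\F_\alpha$ for a deterministic $\alpha<1$. By stationarity, we may replace $W'$ by $W_\theta$.
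\end{proof}

\subsection{Moving the unobserved zeros}

\begin{lem}\label{move}
Let $\alpha<1$. If, with positive probability, some nonzero $h\in\F_\alpha$ vanishes on $Z\cap W_\theta$, then $W_\theta$ does not determine $Z$.
\end{lem}

\begin{proof}
Write $S=Z\cap W_\theta$. For an integer $R$, put $W^R=W_\theta\cap B_R$ and $X=S\cap B_R$. By \eqref{KR}, the conditional law $\mu_R$ of $F$ given $X$ is proportional to $V(F)\gamma_X(dF)$. Here
$$V(F)=\prod_{x\in X}|J(x)|^2$$
if $F$ has no zero on $\partial W^R$ and exactly $\#X$ zeros in $W^R$, counted with multiplicity. Otherwise $V(F)=0$.

Let $\mu$ be the conditional law of $F$ given $S$. With $E$ as in Lemma \ref{as}, let
$$\mathcal G_t=\{F:\ F^*\geq t\jb z^{-8m}\text{ on }E\}.$$
By martingale convergence, almost surely $\mu_R\to\mu$ weakly for the topology of locally uniform convergence, and $\mu_R(\mathcal G_t)\to\mu(\mathcal G_t)$ for all rational $t>0$. By Lemma \ref{as}(iii), $\mu(\mathcal G_t)\to1$ as $t\to0$.

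Fix a configuration $S$ with these properties on which some nonzero $h\in\F_\alpha$ vanishes. Fix a rational $t$ with $\mu(\mathcal G_t)>1/2$. After multiplying $h$ by a small constant, the map $\mathbf h=(h,0,\dots,0)$ has norm at most $1$ in $\F_1^m$ and satisfies $|\mathbf h|e^{-|z|^2/2}<t\jb z^{-8m}$ everywhere.

Let $\xi$ be uniform on the unit circle, and put
$$
\rho(F,\xi)=e^{-2\Re\langle F,\xi\mathbf h\rangle-\|\mathbf h\|^2}\,\frac{V(F+\xi\mathbf h)}{V(F)}.
$$
The inner product is that of $\F_1^m$, and it converges absolutely because $\alpha<1$. Since $\mathbf h$ vanishes on $X$, it belongs to the Cameron-Martin space of $\gamma_X$. Hence, for $\Theta\geq0$,
\begin{equation}\label{CM}
\int\Theta(F+\xi\mathbf h)\,\rho(F,\xi)\,d\mu_R\leq\int\Theta\,d\mu_R.
\end{equation}

Let $F\in\mathcal G_t$ with $V(F)>0$. Then $|\mathbf h|<|F|$ on $\partial W^R$. By Rouch\'e's theorem, the number of zeros of $F+\xi\mathbf h$ in $W^R$ is constant for $|\xi|\leq1$. So $V(F+\xi\mathbf h)$ is the squared modulus of a polynomial in $\xi$, and its logarithm is subharmonic. This gives
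$$\E_\xi\log\rho(F,\xi)\geq-\|\mathbf h\|^2\geq-1.$$
By \eqref{CM} with $\Theta=1$, the positive part of $\log\rho$ has integral at most $1$. Its negative part therefore has integral at most $2$ over $\{F\in\mathcal G_t\}$. By Markov's inequality, for large $R$ we have $\rho\geq e^{-8}$ outside an event of probability at most $\frac14+\frac12$.

Using \eqref{CM} again and letting $R\to\infty$, we obtain
\begin{equation}\label{shift}
\int\E_\xi\,\Theta(F+\xi\mathbf h)\,d\mu\leq e^8\int\Theta\,d\mu+\frac34
\end{equation}
for all continuous $\Theta$ with values in $[0,1]$. By approximation in $L^1$, the same holds for Borel $\Theta$.

Suppose that $W_\theta$ determines $Z$. For almost every $S$, the measure $\mu$ is then carried by the maps with one and the same zero set $Z$. Apply \eqref{shift} to the indicator of the complement of this class of maps. With probability at least $1/4$, both $F$ and $F+\xi\mathbf h$ vanish on $Z$. So $h$ vanishes on $Z$.

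By Theorem \ref{noether}, applied to a half-space, $h=P\cdot F$ for a polynomial $P$. For large $s$, \eqref{indep} gives
$$c\jb\zeta^{-C}e^{|\zeta|^2/2}\|P(\zeta,\cdot)\|\leq\|h(\zeta,\cdot)\|_s\leq Ce^{\alpha|\zeta|^2/2}.$$
This forces $P=0$, which contradicts $h\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and its corollaries}

Let $\theta>\arcsin(1/m)$. Given $Z\cap W_\theta$, sample a conditionally independent copy $F'$ of $F$. The components of each map are admissible, and they vanish on the zeros of the other map in $W_\theta$. By Theorem \ref{noether}, the two maps almost surely have the same zero set. Thus the conditional law of $Z$ given $Z\cap W_\theta$ is a point mass, and $W_\theta$ determines $Z$.

If a wedge determines $Z$, so does every wider wedge. Let $\theta_m$ be the infimum of the openings that determine $Z$. We have just shown that $\theta_m\leq\arcsin(1/m)$.

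Take $b=1/2$. By Lemma \ref{tau}(i), we can choose $a$ so large that $4\cdot2^q\tau(a,1/2)<1/2$. Then \eqref{criterion} holds for all small $\theta$, and Lemmas \ref{construct} and \ref{move} give $\theta_m>0$.

Now let $m=2$ and $\theta<\pi/6$. Choose $a>2$ with $a\sin\theta<1$. By Lemma \ref{tau}(ii), \eqref{criterion} holds with $b=1-\delta$ for small $\delta$. So $W_\theta$ does not determine $Z$, and $\theta_2=\arcsin(1/2)=\pi/6$. This proves Theorem \ref{main}.

Every open half-space is the image of $W_\pi$ under a unitary map and a translation, and these preserve the law of $Z$. This gives Corollary \ref{half}.

For Corollary \ref{compact}, write the sections in normal coordinates and a preferred holomorphic frame. After rescaling, their covariance kernel converges locally uniformly to $e^{z\cdot\bar z'}$ \cite[Theorem 3.1]{BSZ1}. So the rescaled maps converge in distribution to $F$. As the zeros of $F$ are simple, $Z_n$ converges in distribution to $Z$ in the vague topology. Hence
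$$\operatorname{err}_\theta(\varphi)=\inf_{\mathfrak p}\E\min\{1,|Z(\varphi)-\mathfrak p(Z)|\}.$$
The variables $\mathfrak p(Z)$ are dense, for convergence in probability, among the measurable functions of $Z\cap W_\theta$. Thus $\operatorname{err}_\theta(\varphi)$ vanishes for all $\varphi$ exactly when $W_\theta$ determines $Z$, and Theorem \ref{main} applies. \qed

\begin{thebibliography}{99}

\bibitem{AW} J.-M. Aza\"is and M. Wschebor, \emph{Level sets and extrema of random processes and fields}, Wiley, 2009.

\bibitem{BA} B. Berndtsson and M. Andersson, Henkin-Ramirez formulas with weight factors, \emph{Ann. Inst. Fourier} 32 (1982), 91--110.

\bibitem{BO} B. Berndtsson and J. Ortega-Cerd\`a, On interpolation and sampling in Hilbert spaces of analytic functions, \emph{J. Reine Angew. Math.} 464 (1995), 109--128.

\bibitem{BSZ1} P. Bleher, B. Shiffman and S. Zelditch, Universality and scaling of correlations between zeros on complex manifolds, \emph{Invent. Math.} 142 (2000), 351--395.

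\bibitem{BSZ2} P. Bleher, B. Shiffman and S. Zelditch, Correlations between zeros and supersymmetry, \emph{Comm. Math. Phys.} 224 (2001), 255--269.

\bibitem{FY} R. Feng and D. Yao, Smallest distances between zeros of Gaussian analytic functions, arXiv:2604.26316.

\bibitem{GK} S. Ghosh and M. Krishnapur, Rigidity hierarchy in random point fields: random polynomials and determinantal processes, arXiv:1510.08814.

\bibitem{GL1} S. Ghosh and J. L. Lebowitz, Number rigidity in superhomogeneous random point fields, arXiv:1601.04216.

\bibitem{GL2} S. Ghosh and J. L. Lebowitz, Generalized stealthy hyperuniform processes: maximal rigidity and the bounded holes conjecture, arXiv:1707.04328.

\bibitem{GP} S. Ghosh and Y. Peres, Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues, \emph{Duke Math. J.} 166 (2017), 1789--1858.

\bibitem{H1} L. H\"ormander, $L^2$ estimates and existence theorems for the $\db$ operator, \emph{Acta Math.} 113 (1965), 89--152.

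\bibitem{H2} L. H\"ormander, Generators for some rings of analytic functions, \emph{Bull. Amer. Math. Soc.} 73 (1967), 943--949.

\bibitem{H3} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem{KN} A. Kiro and A. Nishry, Rigidity for zero sets of Gaussian entire functions, \emph{Electron. Commun. Probab.} 24 (2019).

\bibitem{Ko} A. Kononova, Uniqueness sets with angular density for spaces of entire functions, I. Basics, arXiv:2503.07225.

\bibitem{LR1} R. Lachi\`eze-Rey, Rigidity of random stationary measures and applications to point processes, arXiv:2409.18519.

\bibitem{LR2} R. Lachi\`eze-Rey, Maximal rigidity of random measures and uniqueness pairs: stealthy processes, quasicrystals and periodicity, arXiv:2512.10686.

\bibitem{La} H. J. Landau, Necessary density conditions for sampling and interpolation of certain entire functions, \emph{Acta Math.} 117 (1967), 37--52.

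\bibitem{Le} B. Ja. Levin, \emph{Distribution of zeros of entire functions}, Amer. Math. Soc., 1964.

\end{thebibliography}

\end{document}
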